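\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{natbib}
\usepackage[margin=1in]{geometry}

\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\law}{law}

\title[Sakhanenko's inequality in every dimension]{Gaussian approximation of heavy-tailed sums: Sakhanenko's inequality in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
How closely can rectangular sums of independent random variables be coupled with a Brownian sheet when only $p$ moments exist? We show that the one-parameter answer holds in every dimension. For all $p>2$, there is a coupling under which the $p$-th moment of the maximal error is at most a constant times the sum of the $p$-th moments of the summands. For i.i.d.\ arrays on $\mathbb N^d$, the almost sure rate $o((n_1\cdots n_d)^{1/p})$ is attainable if and only if $\E|X|^p(1+\log^+|X|)^{d-1}<\infty$. Both results follow from an inequality for sequential empirical processes with unbounded multipliers, which requires neither densities nor identical distributions and loses no logarithmic factor. We also identify its range of validity. If the index class has discrepancy exponent $a$, the inequality holds for $2<p<1/a$ and fails for $p>1/a$.
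\end{abstract}

\maketitle

\section{Introduction}

When summands are heavy-tailed, no Gaussian process can follow their partial sums more closely than the size of the largest jump. In one parameter, this is essentially the only obstruction. If $X_1,X_2,\ldots$ are i.i.d.\ and centred, with a finite moment of order $p>2$, their partial sums can be coupled with Brownian motion with error $o(n^{1/p})$ \citep{KMT,Major}. More generally, \citet{Sak85} proved that independent centred variables $X_i$ can be coupled with independent centred Gaussians $Y_i$ of the same variances so that
\begin{equation}\label{eq_sak}
\E\max_{k\le n}\Big|\sum_{i\le k}(X_i-Y_i)\Big|^p\le C_p\sum_{i\le n}\E|X_i|^p .
\end{equation}

Much less is known when the summands are indexed by $\mathbb N^d$ and summed over rectangles. In a cube of side $N$, the largest summand suggests the rate $N^{d/p}$. The best general bound we know of is due to \citet{Rio93}. Up to a power of $\log N$, it is $\max\{N^{d/p},N^{(d-1)/2}\}$. It therefore stops improving at $p=2d/(d-1)$, which is four moments in the plane and three in space. Rio's theorem covers many classes of sets, and its second term is unavoidable for some of them, such as Euclidean balls.

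Is that term needed for rectangles? More generally, which index classes admit an inequality like \eqref{eq_sak}? This paper answers the first question in the negative: \eqref{eq_sak} holds for rectangles in every dimension and for every $p>2$. We deduce necessary and sufficient moment conditions for the corresponding almost sure rates. The answer to the second question is given by combinatorial discrepancy, whose growth exponent determines the critical value of $p$. Our inequality also allows the observation sites to be random. It thus covers marked empirical processes and function classes with an unbounded envelope.

The proof has two parts. First, we compare a sum of $m$ fixed vectors with random signs to a Gaussian sum, at a cost polylogarithmic in $m$. Second, we replace each summand by the average of $1,2,4,\ldots$ independent copies, and restore the lost covariance at each doubling with independent Gaussian noise. Conditionally on the copies, each doubling is a problem about random signs. We sort its terms by magnitude, so that a term pays a logarithm of its \emph{rank} and never of the sample size. The errors are then summable over both ranks and doublings. Neither truncation of the summands nor the Hungarian construction is used.

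These results belong to the literature on multiparameter invariance principles. Besides Rio's work on independent arrays, this literature contains approximations for dependent fields, for example \citet{Balan}, \citet{BS} and \citet{BK}. Vector-valued summands with a single time parameter are treated by \citet{Einmahl}. In one parameter, \citet{Sak06} gave bounds in terms of truncated power moments, and we state our inequality for a class of moment functions that includes these.

They also bear on the strong approximation of empirical processes \citep{Massart,Kolt,Rio94,BM,CY}. The sharpest multivariate rates in these papers rest on dyadic partitions, and use regularity of the sampling law together with boundedness or tail conditions. Our only assumption on the law is a moment of the envelope. The use of discrepancy to obtain lower bounds for such approximations goes back to \citet{Beck}.

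On the technical side, we couple random signs by the martingale embedding method of \citet{EMZ}. Their bounds are for the Euclidean norm, and we obtain bounds in any norm by estimating matrix square roots in operator norm. The factorisation constant that measures the size of a class comes from vector balancing \citep{MNT,DNTT}. Our converse uses the Gaussian partial colouring argument of \citet{Gian}.

Section \ref{sec_setting} states the main inequality. Section \ref{sec_classes} verifies its hypothesis for rectangles and VC-type classes. Section \ref{sec_results} gives the almost sure rates, and Section \ref{sec_conclusion} concludes. Proofs are in the Appendix.

\section{Setting}\label{sec_setting}

Let $\F$ be a countable, uniformly bounded class of measurable real functions on a standard Borel space $\mathcal Z$. Let $(\eta_i,Z_i)$, $i\ge1$, be independent random elements of $\R\times\mathcal Z$, with $\E\eta_i^2<\infty$. The pairs need not be identically distributed, and $\eta_i$ may depend on $Z_i$ in any way. Let $G_i$ be independent centred Gaussian processes on $\F$, where $G_i$ has the covariance of $(\eta_if(Z_i))_{f\in\F}$. Given a coupling of the data with the $G_i$, define
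\[
\Delta_n=\max_{k\le n}\ \sup_{f\in\F}\Big|\sum_{i\le k}\big(\eta_if(Z_i)-\E[\eta_if(Z_i)]-G_i(f)\big)\Big| .
\]
Deterministic $Z_i$ give set-indexed sums. A class with an unbounded envelope $F>0$ is covered by taking $\eta_i=F(Z_i)$ and replacing each $f$ with $f/F$.

We use two measures of the size of $\F$. The first is its discrepancy,
\[
\disc_\F(m)=\sup_{k\le m}\ \sup_{z_1,\ldots,z_k}\ \min_{\varepsilon\in\{\pm1\}^k}\ \sup_{f\in\F}\Big|\sum_{l\le k}\varepsilon_lf(z_l)\Big| .
\]
For the second, given vectors $x_1,\ldots,x_m$ in a normed space, put
\[
\gamma(x_1,\ldots,x_m)=\inf\big\{\E\|Tg\|:\ Tu_l=x_l\text{ and }|u_l|\le1\text{ for all }l\big\}.
\]
Here $T$ ranges over linear maps from a finite-dimensional Euclidean space, the $u_l$ belong to that space, and $g$ is a standard Gaussian vector in it. Let $\gamma_\F(m)$ be the supremum of $\gamma$ over families of $m$ vectors of the form $(f(z))_{f\in\F}\in\ell^\infty(\F)$.

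Finally, call $H:[0,\infty)\to[0,\infty)$ \emph{$(q,r)$-admissible} if it vanishes exactly at zero, $H(x)/x^q$ is nondecreasing, and $H(x)/x^r$ is nonincreasing. Examples are $x^p$ for $q\le p\le r$, and $\min\{x^q,x^r\}$.

\begin{proposition}\label{prop_main}
Let $0<a<1/2$ and $2<q\le r<1/a$, and let $H$ be $(q,r)$-admissible.
\begin{enumerate}
\item Suppose that $\gamma_\F(m)\le Km^a$ for all $m$. Then, for every $n$, there is a coupling such that
\begin{equation}\label{eq_main}
\E H(\Delta_n/K)\le C\sum_{i\le n}\E H(|\eta_i|),
\end{equation}
where $C$ depends only on $a$, $q$ and $r$.
\item The same conclusion holds if $\disc_\F(m)\le Km^a$ for all $m$.
\item Conversely, fix $p>2$ and $K$. Suppose that a coupling with $\E\Delta_n^p\le K^p\sum_{i\le n}\E|\eta_i|^p$ exists for all $n$, all deterministic $Z_i$ and all bounded i.i.d.\ $\eta_i$. Then $\disc_\F(m)\le C_pKm^{1/p}$ for all $m$.
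\end{enumerate}
\end{proposition}

\begin{proof}
See Appendix \ref{app_main}.
\end{proof}

With $H(x)=x^p$, the first part is \eqref{eq_sak} with a supremum over $\F$ added to the maximum over time. Its constant does not depend on the sample size, the laws of the observations or their covariances. By Markov's inequality, it also gives $\PP[\Delta_n>x]\le CK^px^{-p}\sum_i\E|\eta_i|^p$ for all $x>0$.

The second and third parts locate the critical moment. Let
\[
a_\F=\limsup_{m\to\infty}\frac{\log(1+\disc_\F(m))}{\log m}.
\]
Then the analogue of \eqref{eq_sak} for $\F$ holds when $2<p<1/a_\F$, and fails when $p>1/a_\F$.

\begin{remark}[On the critical moment]
The bound $\disc_\F(m)=O(m^{1/p})$ does not suffice for the inequality of order $p$. Take $\mathcal Z=\mathbb N$, and let $\F$ consist of all finitely supported functions whose nonzero absolute values are $k^{1/p-1}$, $k=1,\ldots,m$, each taken once, for some $m$. Then $\sup_f|\sum_ky_kf(k)|=\sum_ky_k^*k^{1/p-1}$, where $y^*$ is the decreasing rearrangement of $|y|$. Cancelling repeated points in pairs shows that $\disc_\F(m)\le pm^{1/p}$. Now take $Z_k=k$ and $\eta_k=\pm k^{-1/p}$ with equal probabilities. In every coupling, $\eta_k$ differs from its Gaussian counterpart by at least $ck^{-1/p}$ in mean. Jensen's inequality gives $\E\Delta_n\ge c\sum_{k\le n}1/k$, which is not $O((\sum_{k\le n}1/k)^{1/p})$.
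\end{remark}

\section{Index classes}\label{sec_classes}

For the classes most often used in applications, $\gamma_\F$ can be bounded directly.

\begin{proposition}\label{prop_classes}
The following bounds hold for all $m$.
\begin{enumerate}
\item If $\F$ consists of indicators of axis-parallel rectangles in $\R^d$, bounded or not, then $\gamma_\F(m)\le C_d(\log 2m)^{d+1/2}$.
\item Let $v\ge2$, and suppose that $|f|\le1$ for all $f\in\F$. Suppose that, for every finitely supported probability $Q$ and every $\delta\in(0,1]$, the class $\F$ contains a $\delta$-net in $L^2(Q)$ with at most $A\delta^{-v}$ elements. Then $\gamma_\F(m)\le C_{A,v}\,m^{1/2-1/v}(\log 2m)^3$.
\end{enumerate}
\end{proposition}

\begin{proof}
See Appendix \ref{app_classes}.
\end{proof}

For rectangles, Proposition \ref{prop_main} therefore applies with every $a>0$. In particular, let $X_1,\ldots,X_n$ be independent centred variables placed at arbitrary sites $z_1,\ldots,z_n\in\R^d$. For every $p>2$, they can be coupled with independent centred Gaussians $Y_i$ of the same variances so that
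\begin{equation}\label{eq_rect}
\E\sup_{R\text{ rectangle}}\Big|\sum_{i:\,z_i\in R}(X_i-Y_i)\Big|^p\le C_{p,d}\sum_{i\le n}\E|X_i|^p .
\end{equation}

For the VC-type classes of the second part, the inequality holds when $2<p<2v/(v-2)$, and for every $p>2$ when $v=2$. This threshold cannot be raised in general. Half-spaces in $\R^d$, $d\ge2$, have $v=2d$ by Haussler's packing lemma, and discrepancy at least $cm^{1/2-1/(2d)}$ by Alexander's theorem \citep[see][Chapters 5 and 6]{Mat}. Their critical moment is thus exactly $2d/(d-1)$.

\section{Almost sure rates}\label{sec_results}

For $n\in\mathbb N^d$, write $|n|=n_1\cdots n_d$, and order $\mathbb N^d$ coordinatewise.

\begin{proposition}\label{prop_as}
Fix $p>2$.
\begin{enumerate}
\item Let $(X_k)_{k\in\mathbb N^d}$ be i.i.d.\ copies of $X$, with mean zero and variance one, and let $S_n=\sum_{k\le n}X_k$.
\begin{enumerate}
\item There is a coupling with a Brownian sheet $W$ such that
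\[
S_n-W(n)=o(|n|^{1/p})\quad\text{a.s., as }|n|\to\infty,
\]
if and only if $\E|X|^p(1+\log^+|X|)^{d-1}<\infty$.
\item There is a coupling such that
\[
\max_{n\in\{1,\ldots,N\}^d}|S_n-W(n)|=o(N^{d/p})\quad\text{a.s.}
\]
if and only if $\E|X|^p<\infty$.
\end{enumerate}
\item Let $\F$ and $H$ be as in part 1 or 2 of Proposition \ref{prop_main}. If $0<b_i\uparrow\infty$ and $\sum_i\E H(|\eta_i|/b_i)<\infty$, there is a single coupling under which $\Delta_n=o(b_n)$ a.s. In particular, if $p<1/a$ and the $\eta_i$ are identically distributed with $\E|\eta_1|^p<\infty$, there is a coupling under which $\Delta_n=o(n^{1/p})$ a.s.
\end{enumerate}
\end{proposition}

\begin{proof}
See Appendix \ref{app_as}.
\end{proof}

The first part extends the theorem of \citet{KMT} and \citet{Major} to every dimension. Item (a) allows arbitrarily thin rectangles, since only the volume must diverge. Item (b) removes both the logarithms and the term $N^{(d-1)/2}$ from Rio's bound in the case of rectangles.

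The second part applies to random designs. Let $(\eta_i,Z_i)$ be i.i.d.\ in $\R\times\R^d$, with any joint law such that $\E|\eta_1|^p<\infty$. The marked empirical process $\sum_{i\le n}\eta_i\one\{Z_i\le t\}$, which underlies specification tests in regression \citep{Stute}, is then, after centring, within $o(n^{1/p})$ of a Gaussian process with the same covariance, uniformly in $t\in\mathbb Q^d$. The rate does not depend on $d$.

\section{Concluding remarks}\label{sec_conclusion}

We have shown that Sakhanenko's inequality, and the rate $o(n^{1/p})$ that follows from it, hold for rectangular sums in every dimension. For a general index class, they hold for all moments below the reciprocal of its discrepancy exponent, and the inequality fails above it.

Some questions remain. At the critical moment the discrepancy bound alone is insufficient, and we do not know whether the inequality holds there for half-spaces. We have not tracked the growth of the constants in $p$, so our results do not determine the optimal rate under exponential moments. It would also be useful to combine \eqref{eq_main} with blocking arguments in order to treat dependent fields.

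\appendix

\section{Proof of Proposition \ref{prop_main}}\label{app_main}

Throughout, $E$ is a finite-dimensional normed space, and no constant depends on $E$. We write $\|U\|_{L^s}=(\E\|U\|^s)^{1/s}$, using the operator norm for matrices. The $s$-Wasserstein distance on $E$ is $\W_s$, and $\N(\mu,\Sigma)$ is a possibly degenerate Gaussian law. Independent fair signs are denoted by $\varepsilon_l$, and $\ell=\log(8m)$.

We use the following standard facts. For a linear map $T$, a square matrix $A$ and $s\ge2$,
\begin{equation}\label{eq_gauss}
\|Ty\|\le\sqrt{\pi/2}\,|y|\,\E\|Tg\|,\qquad
\|TAg\|_{L^s}\le\|A\|\,\|Tg\|_{L^s}\le C\sqrt s\,\|A\|\,\E\|Tg\| .
\end{equation}
The middle inequality, which is valid for all $s\ge1$, follows by adding independent noise of covariance $\|A\|^2I-AA^\top$ to $Ag$ and applying Jensen's inequality. The last one follows from Gaussian concentration.

The functional $\gamma$ is homogeneous. It does not increase when a family is replaced by vectors in its absolutely convex hull. Taking direct sums shows that it is subadditive under unions of families. Projecting onto the span of the $u_l$ shows that, for $m$ vectors, the Euclidean space may be taken to be $\R^m$.

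\subsection{Square roots of random covariance matrices}

\begin{lemma}\label{lem_sqrt}
Let $u_1,\ldots,u_m$ be independent random vectors in the unit ball of $\R^k$, with $k\le2m$. Put $A=\sum_lu_lu_l^\top$ and $B=\E A$. For $s\ge2$,
\[
\|A^{1/2}-B^{1/2}\|_{L^s}\le C\ell\sqrt{s+\ell},
\]
where $C$ is an absolute constant.
\end{lemma}

\begin{proof}
For $\tau>0$, let $v_l=(B+\tau)^{-1/2}u_l$ and
\[
R_\tau=(B+\tau)^{-1/2}(A-B)(B+\tau)^{-1/2}=\sum_l\big(v_lv_l^\top-\E v_lv_l^\top\big).
\]
Each summand has norm at most $b=1/\tau$. The sum of their expected squares is at most $\tau^{-1}B(B+\tau)^{-1}$, whose norm is at most $\sigma^2=\tau^{-1}\min\{1,m/\tau\}$. The matrix Bernstein inequality \citep[Theorem 1.4]{Tropp} gives
\[
\PP[\|R_\tau\|\ge t]\le2k\exp\Big(-\frac{t^2}{2\sigma^2+2bt/3}\Big).
\]
Integrating, we obtain $\|R_\tau\|_{L^s}\le C(\sigma\sqrt h+h/\tau)$, where $h=s+\ell$.

Next, we have
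\[
\|(B+\tau)^{-1}-(A+\tau)^{-1}\|\le\tau^{-1}\min\{1,2\|R_\tau\|\}.
\]
Indeed, both inverses lie between $0$ and $\tau^{-1}I$. Their difference is $(B+\tau)^{-1/2}[I-(I+R_\tau)^{-1}](B+\tau)^{-1/2}$, and the bracket has norm at most $2\|R_\tau\|$ when $\|R_\tau\|\le1/2$. Now apply Minkowski's inequality to the identity
\[
A^{1/2}-B^{1/2}=\frac1\pi\int_0^\infty\big[(B+\tau)^{-1}-(A+\tau)^{-1}\big]\sqrt\tau\,d\tau .
\]
The $L^s$ norm of the left side is at most
\[
\int_0^h\frac{d\tau}{\sqrt\tau}+C\int_h^\infty\Big(\frac{\sqrt h\min\{1,\sqrt{m/\tau}\}}{\tau}+\frac h{\tau^{3/2}}\Big)d\tau\le C\ell\sqrt h .\qedhere
\]
\end{proof}

\subsection{Two conditional comparisons}

Fix $x_l,x_l'\in E$, $l\le m$. Let $y_l$ equal $x_l$ or $x_l'$ with probability one half each, independently over $l$. Put $V=\sum_ly_l\otimes y_l$, and define
\[
\alpha=\W_r\Big(\law\Big(\sum_l\varepsilon_lx_l\Big),\ \N\Big(0,\sum_lx_l\otimes x_l\Big)\Big),\qquad
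\beta=\big\|\W_r\big(\N(0,V),\N(0,\E V)\big)\big\|_{L^r}.
\]
Thus $\alpha$ is the cost of replacing signs with Gaussians, and $\beta$ is the cost of replacing a realised covariance with its mean.

\begin{lemma}\label{lem_two}
For $r\ge2$, we have $\alpha\le C_r\ell^2\gamma(x_1,\ldots,x_m)$ and $\beta\le C_r\ell^{3/2}\gamma(x_1,x_1',\ldots,x_m,x_m')$.
\end{lemma}

\begin{proof}
We begin with $\beta$. Given a factorisation of the $2m$ vectors through $T:\R^{2m}\to E$, write $y_l=Tu_l$ with independent $u_l$ in the unit ball. Define $A$ and $B$ as in Lemma \ref{lem_sqrt}. Conditionally on the $u_l$, the vectors $TA^{1/2}g$ and $TB^{1/2}g$ couple the two Gaussian laws. By \eqref{eq_gauss}, their distance in $L^r$ is at most $C_r\|A^{1/2}-B^{1/2}\|\,\E\|Tg\|$. Lemma \ref{lem_sqrt} gives the claim.

For $\alpha$, write $x_l=Tu_l$ with $u_l$ in the unit ball of $\R^m$. We use the coupling of \citet{EMZ}. Let $w_1,\ldots,w_m$ be independent real Brownian motions, and let $\tau_l$ be the exit time of $w_l$ from $(-1,1)$. Then $\E\tau_l=1$ and $\PP[\tau_l>t]\le Ce^{-t}$. The martingale $U_t=\sum_lw_l(t\wedge\tau_l)u_l$ ends at a copy of $\sum_l\varepsilon_lu_l$. Its quadratic variation has density
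\[
A_t=\sum_l\one\{t\le\tau_l\}u_lu_l^\top .
\]
On an enlarged filtered space, there is therefore a Brownian motion $w$ in $\R^m$ with $dU_t=A_t^{1/2}dw_t$. Let $B_t=\E A_t$ and $D_t=A_t^{1/2}-B_t^{1/2}$. Since $\int_0^\infty B_t^{1/2}dw_t$ has law $\N(0,\sum_lu_lu_l^\top)$,
\[
\alpha\le\Big\|T\int_0^\infty D_t\,dw_t\Big\|_{L^r}.
\]

Put $t_0=2r\ell$. By Lemma \ref{lem_sqrt} with $s=2r\ell$ and Markov's inequality, there is $h=C_r\ell^{3/2}$ such that $\PP[\|D_t\|>h]\le e^{-2r\ell}$ for every $t$. Split $D_t=D_t'+D_t''$, where $D_t'=D_t\one\{t\le t_0,\ \|D_t\|\le h\}$.

Let $\tilde w$ be a further Brownian motion, independent of everything else. By L\'evy's characterisation,
\[
\int_0^{t_0}D_t'\,dw_t+\int_0^{t_0}\big(h^2I-(D_t')^2\big)^{1/2}d\tilde w_t\ \sim\ \N(0,h^2t_0I).
\]
The second integral has conditional mean zero given the first. Jensen's inequality and \eqref{eq_gauss} yield
\[
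\Big\|T\int D_t'\,dw_t\Big\|_{L^r}\le h\sqrt{t_0}\,\|Tg\|_{L^r}\le C_r\ell^2\,\E\|Tg\| .
\]

It remains to bound the contribution of $D''$. Since $\|D_t\|\le\sqrt m$, we have $\|D_t''\|_{L^r}\le\sqrt m\,e^{-2\ell}$ for $t\le t_0$. For $t>t_0$,
\[
\|D_t''\|_{L^r}\le\sqrt m\Big(\PP[\max\nolimits_l\tau_l\ge t]^{1/r}+\PP[\tau_1\ge t]^{1/2}\Big)\le Cme^{-t/r}.
\]
The Burkholder--Davis--Gundy inequality in Euclidean space, whose constant depends only on $r$, gives
\[
\Big\|\int D_t''\,dw_t\Big\|_{L^r}^2\le C_r\,m\int_0^\infty\|D_t''\|_{L^r}^2\,dt\le C_r .
\]
The first inequality in \eqref{eq_gauss} completes the proof.
\end{proof}

We now remove the logarithms. Let $\D\subseteq E$ be a set such that, for some $0<b<1/r$,
\begin{equation}\label{eq_dict}
\gamma(\xi_1,\ldots,\xi_m)\le m^b\quad\text{for all }m\text{ and all }\xi_1,\ldots,\xi_m\in\D .
\end{equation}
Let $\D_2=\{s\xi+t\xi':\xi,\xi'\in\D,\ |s|+|t|\le1\}$.

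\begin{lemma}\label{lem_sort}
If $x_l,x_l'\in c_l\D_2$ with $c_l\ge0$, then $\alpha+\beta\le C_{b,r}\big(\sum_lc_l^r\big)^{1/r}$.
\end{lemma}

\begin{proof}
Order the indices so that $c_1\ge c_2\ge\cdots$, and put $c=(\sum_lc_l^r)^{1/r}$. In the block $2^j\le l<2^{j+1}$, we have $c_l\le2^{-j/r}c$. The vectors of this block lie in $2^{-j/r}c$ times the absolutely convex hull of $2^{j+2}$ elements of $\D$. By Lemma \ref{lem_two}, the values of $\alpha$ and $\beta$ for the block are at most $C_r(j+1)^2\,2^{j(b-1/r)}c$. The laws being compared are convolutions of their counterparts for the blocks, and $\W_r$ is subadditive under convolution. Summing over $j$ proves the lemma.
\end{proof}

\subsection{Doubling}

For laws $\mu,\nu$ on $E$, let $\W_H(\mu,\nu)=\inf(\E H(\|U-U'\|))^{1/r}$, where the infimum is over couplings. The function $H^{1/r}$ is continuous and increasing. It is subadditive because $H^{1/r}(x)/x$ is nonincreasing. Hence $\W_H$ is the $r$-Wasserstein distance for a metric that generates the usual topology of $E$. It satisfies the triangle inequality, is lower semicontinuous under weak convergence, and does not increase when both laws are convolved with a third. The infimum is attained, and $\W_H^r$ between two mixtures is at most the average of $\W_H^r$ between their components \citep[Chapters 4 and 6]{Villani}.

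Admissibility gives $H(\lambda x)\le\max\{\lambda^q,\lambda^r\}H(x)$. It also gives $H(x)\le H(y)(1+(x/y)^r)$ for $y>0$, so that $\E H(R)\le2H(\|R\|_{L^r})$ for every random variable $R\ge0$. Finally, $t\mapsto H(t^{1/r})$ is subadditive. Under the hypothesis of Lemma \ref{lem_sort}, we therefore have
\begin{align}
\W_H^r\Big(\law\Big(\sum_l\varepsilon_lx_l\Big),\N\Big(0,\sum_lx_l\otimes x_l\Big)\Big)&\le2H(\alpha)\le C\sum_lH(c_l),\label{eq_A}\\
\E\,\W_H^r\big(\N(0,V),\N(0,\E V)\big)&\le4H(\beta)\le C\sum_lH(c_l).\label{eq_B}
\end{align}

\begin{lemma}\label{lem_double}
Let $(\eta_i,\xi_i)$, $i\le n$, be independent random elements of $\R\times\D$, where $\D$ satisfies \eqref{eq_dict}. Suppose that $L=\sum_i\E H(|\eta_i|)<\infty$. Let $\mu$ and $\Sigma$ be the mean and covariance of $\sum_i\eta_i\xi_i$. Then
\[
\W_H^r\Big(\law\Big(\sum_i\eta_i\xi_i\Big),\N(\mu,\Sigma)\Big)\le C_{b,q,r}\,L .
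\]
\end{lemma}

\begin{proof}
The set $\D$ is bounded by \eqref{eq_gauss} and \eqref{eq_dict}, and $q>2$, so second moments exist. Let $X_{il}=\eta_{il}\xi_{il}$ and $X'_{il}=\eta'_{il}\xi'_{il}$, $l\ge1$, be independent copies of the $i$-th summand. Put
\[
Y_{il}=\tfrac12(X_{il}-X_{il}'),\qquad c_{il}=\max\{|\eta_{il}|,|\eta_{il}'|\}.
\]
Then $Y_{il}\in c_{il}\D_2$, and $\sum_i\E H(c_{il})\le2L$ for each $l$. For $N\in\{1,2,4,\ldots\}$, define
\[
M_N=\frac1N\sum_{i}\sum_{l\le N}X_{il},\quad
\bar M_N=\frac1{2N}\sum_i\sum_{l\le N}(X_{il}+X_{il}'),\quad
Q_N=\frac1N\sum_i\sum_{l\le N}Y_{il}\otimes Y_{il}.
\]
Note that $\bar M_N$ has the law of $M_{2N}$. By the law of large numbers, $M_N\to\mu$ and $Q_N\to\Sigma/2$ almost surely.

\smallskip
\noindent\emph{Replacing signs.} Exchanging $X_{il}$ and $X_{il}'$ preserves the joint law of the copies, fixes $\bar M_N$ and changes the sign of $Y_{il}$. Thus $M_N$ has the law of
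\begin{equation}\label{eq_swap}
\bar M_N+\frac1N\sum_i\sum_{l\le N}\varepsilon_{il}Y_{il},
\end{equation}
with signs independent of the copies. Let $\rho_N$ be the conditional law of the second term given the copies. Applying \eqref{eq_A} with weights $c_{il}/N$ gives
\begin{equation}\label{eq_step1}
\E\,\W_H^r\big(\rho_N,\N(0,Q_N/N)\big)\le CN^{1-q}L .
\end{equation}

\smallskip
\noindent\emph{Replacing the covariance.} Let $N'\ge N$ be a power of two. For each $i$ and $l\le N'$, exchange $Y_{il}$ and $Y_{i,l+N'}$ with probability one half, independently. This preserves the joint law of the $Y_{il}$ and fixes $Q_{2N'}$. Conditionally on the original copies, the new value of $Q_{N'}/N$ is a matrix of the form $V$, with mean $Q_{2N'}/N$. The corresponding weights are $(NN')^{-1/2}\max\{c_{il},c_{i,l+N'}\}$. Hence \eqref{eq_B} gives
\[
\E\,\W_H^r\big(\N(0,Q_{N'}/N),\N(0,Q_{2N'}/N)\big)\le CN'(NN')^{-q/2}L .
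\]
Since $q>2$, the $r$-th roots of these bounds form a convergent geometric series in $N'$. The triangle inequality, lower semicontinuity and Minkowski's inequality imply
\begin{equation}\label{eq_step2}
\E\,\W_H^r\big(\N(0,Q_N/N),\N(0,\Sigma/(2N))\big)\le CN^{1-q}L .
\end{equation}

\smallskip
\noindent\emph{Summing the errors.} Combine \eqref{eq_step1} and \eqref{eq_step2}, translate both conditional laws by $\bar M_N$, and average over the copies. Since $\Sigma$ is deterministic, \eqref{eq_swap} gives
\[
\W_H\big(\law(M_N),\ \law(M_{2N})*\N(0,\Sigma/(2N))\big)\le C(N^{1-q}L)^{1/r}.
\]
Let $\nu_N=\law(M_N)*\N(0,(1-1/N)\Sigma)$. Convolving both laws above with $\N(0,(1-1/N)\Sigma)$ shows that $\W_H(\nu_N,\nu_{2N})\le C(N^{1-q}L)^{1/r}$. Now $\nu_1$ is the law of $\sum_i\eta_i\xi_i$, and $\nu_N$ converges weakly to $\N(\mu,\Sigma)$. Summing over $N$ and using lower semicontinuity proves the lemma.
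\end{proof}

\subsection{Proof of the three parts}

\subsubsection*{Part 1} We may assume that the right side of \eqref{eq_main} is finite. Suppose first that $\F$ is finite. Give $E=\R^{\{1,\ldots,n\}\times\F}$ the supremum norm, and let $\D$ consist of the vectors
\[
\xi(i,z)=\big(\one\{i\le k\}f(z)\big)_{k,f}.
\]
We claim that any $m$ of these satisfy $\gamma\le C\ell^{3/2}\gamma_\F(m)$. Order them so that $i_1\le\cdots\le i_m$, and factorise $(f(z_l))_f=Tu_l$ with $|u_l|\le1$. Consider the dyadic subintervals $I$ of $\{1,\ldots,2^{J-1}\}$, where $J=1+\lceil\log_2m\rceil$. Each $l$ lies in $J$ of them. Each initial segment $\{l:i_l\le k\}$ is the disjoint union of a family $\mathcal I_k$ of at most $J$ of them, which we take to depend only on the segment. Define
\[
\tilde u_l=J^{-1/2}\big(\one\{l\in I\}u_l\big)_I,\qquad
(\tilde Ty)(k,\cdot)=J^{1/2}\sum_{I\in\mathcal I_k}Ty_I .
\]
Then $|\tilde u_l|\le1$ and $\tilde T\tilde u_l=\xi(i_l,z_l)$. For a standard Gaussian $\tilde g$, the array $\tilde T\tilde g$ has at most $m$ distinct nonzero rows, each distributed as $cTg$ for some $c\le J$. Bounding their maximum by their $\ell$-th moments, we get
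\[
\E\|\tilde T\tilde g\|\le m^{1/\ell}J\,\|Tg\|_{L^\ell}\le C\ell^{3/2}\,\E\|Tg\|,
\]
which proves the claim.

Set $b=(a+1/r)/2$. After dividing the norm of $E$ by $C_{a,r}K$, condition \eqref{eq_dict} holds. Apply Lemma \ref{lem_double} with $\xi_i=\xi(i,Z_i)$. The law $\N(\mu,\Sigma)$ is that of $(\sum_{i\le k}(\E[\eta_if(Z_i)]+G_i(f)))_{k,f}$. Taking increments in $k$, we obtain a coupling of the arrays $(\eta_if(Z_i))_{i,f}$ and $(G_i(f))_{i,f}$ that satisfies \eqref{eq_main}.

For countable $\F$, take finite classes $\F_j\uparrow\F$. Extend the coupling for $\F_j$ to a coupling of the two full arrays, using conditional laws. These couplings have fixed marginals on a Polish space, so a subsequence converges weakly. The error over each fixed $\F_j$ is a continuous function of the arrays, so it satisfies \eqref{eq_main} under the limit. Monotone convergence gives \eqref{eq_main} for $\F$. Finally, adjoin $(\eta_i,Z_i)_{i\le n}$ using its conditional law given the first array.

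\subsubsection*{Part 2} \citet{DNTT} prove that their factorisation constant approximates hereditary discrepancy in any norm. In our notation, for $x_1,\ldots,x_m$ in a normed space of dimension $k$,
\[
\gamma(x_1,\ldots,x_m)\le C(1+\log k)^{5/2}\max_{I\subseteq\{1,\ldots,m\}}\ \min_{\varepsilon\in\{\pm1\}^I}\Big\|\sum_{l\in I}\varepsilon_lx_l\Big\| .
\]
Their constant is defined with $\|Tg\|_{L^2}$ in place of $\E\|Tg\|$, and so is at least $\gamma$. Applying this in the span of the vectors gives $\gamma_\F(m)\le C(\log2m)^{5/2}Km^a$. Part 1 now applies with exponent $(a+1/r)/2$. This theorem is not needed for \eqref{eq_rect} or for any other statement about the classes of Proposition \ref{prop_classes}.

\subsubsection*{Part 3} Fix $z_1,\ldots,z_m$, and define the seminorm $\|y\|=\sup_f|\sum_ly_lf(z_l)|$ on $\R^m$. Let the $\eta_l$ be Bernoulli with mean $\theta=1/100$, and put $\sigma^2=\theta(1-\theta)$. By hypothesis, there is a coupling with a standard Gaussian $g$ such that $\E\|\eta-\theta\one-\sigma g\|^p\le K^pm$. Let
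\[
B=\{y:\|y\|\le4Km^{1/p}/\sigma\}.
\]
By Markov's inequality, with probability at least $1/2$ we have both $g\in(\eta-\theta\one)/\sigma+B$ and $\sum_l\eta_l\le m/25$. By the entropy bound for binomial sums, at most $2^{m/4}$ values of $\eta$ satisfy the latter condition. Anderson's inequality then gives $\PP[g\in B]\ge2^{-m/4-1}$.

Since $B$ is symmetric, $\PP[g\in B+y]\ge e^{-|y|^2/2}\PP[g\in B]$. Therefore
\[
\sum_{\varepsilon\in\{\pm1\}^m}\PP[g\in B+\varepsilon/2]\ge2^me^{-m/8}2^{-m/4-1}\ge2^{0.56m-1}.
\]
Some point thus belongs to $B+\varepsilon/2$ for at least $2^{0.56m-1}$ sign vectors. A Hamming ball of radius $m/10$ has at most $2^{0.47m}$ elements. If $m\ge12$, two of these sign vectors, $\varepsilon$ and $\varepsilon'$, must differ in more than $m/10$ places. The vector $(\varepsilon-\varepsilon')/2$ belongs to $2B$. It assigns signs to more than a tenth of the points, at a cost of at most $8Km^{1/p}/\sigma$.

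Repeat this on the unsigned points until fewer than twelve remain. The costs form a geometric series with sum at most $C_pKm^{1/p}$. Each remaining point costs at most $CK$. This follows from the hypothesis with $n=1$, because a centred Bernoulli law is at positive Wasserstein distance from $\N(0,\sigma^2)$. \qed

\section{Proofs of Propositions \ref{prop_classes} and \ref{prop_as}}

\subsection{Index classes}\label{app_classes}

Fix $z_1,\ldots,z_m$, and let $J=1+\lceil\log_2m\rceil$.

\subsubsection*{Part 1} We use the usual dyadic factorisation. Replace each coordinate by its rank among the distinct values of that coordinate. Every point then lies in $J^d$ dyadic boxes of $\{1,\ldots,2^{J-1}\}^d$. Every rectangle of ranks is a disjoint union of at most $(2J)^d$ such boxes. Let $u_l$ be $J^{-d/2}$ times the indicator vector of the boxes containing $z_l$. Let $(Ty)(R)$ be $J^{d/2}$ times the sum of $y$ over the boxes that make up $R$. Then $|u_l|=1$ and $(Tu_l)(R)=\one\{z_l\in R\}$. The vector $Tg$ has at most $(m+1)^{2d}$ distinct coordinates, each of variance at most $2^dJ^{2d}$. Hence $\E\|Tg\|\le C_dJ^{d+1/2}$.

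\subsubsection*{Part 2} Identify $f$ with $(f(z_l))_l\in\R^m$. For $0\le j\le J$, take a $2^{-j}$-net for the empirical measure of the $z_l$. Link each $f$ to a nearest point of the finest net, and each point of the $j$-th net, $j\ge1$, to a nearest point of the previous one. This gives
\[
f=h_0+\cdots+h_J+\rho,\qquad |h_j|\le2^{1-j}\sqrt m,\qquad|\rho|\le2^{-J}\sqrt m,
\]
where $h_j$ ranges over a set $\mathcal H_j$ with at most $A2^{jv}$ elements. Put $\omega_j=2^{j(2-v)}/A$ and
\[
M=I+\sum_{j=0}^J\omega_j\sum_{h\in\mathcal H_j}hh^\top .
\]
The trace of $M$ is at most $(4J+5)m$. At least half of its diagonal entries are therefore at most $\kappa^2=8J+10$. For those indices, set $u_l=M^{1/2}e_l/\kappa$, and define $(Ty)(f)=\kappa\langle f,M^{-1/2}y\rangle$. Then $|u_l|\le1$ and $(Tu_l)(f)=f(z_l)$.

For $h\in\mathcal H_j$, we have $M\succeq I+\omega_jhh^\top$, so
\[
h^\top M^{-1}h\le\min\{1/\omega_j,|h|^2\}\le C\min\{2^{j(v-2)},4^{-j}m\}\le Cm^{1-2/v}.
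\]
The remainders satisfy $\E\sup_\rho|\langle\rho,M^{-1/2}g\rangle|\le2^{-J}m\le1$. Bounding the Gaussian maximum over each $\mathcal H_j$, we obtain
\[
\E\|Tg\|\le C\kappa\Big(1+m^{1/2-1/v}\sum_{j\le J}\sqrt{j+1}\Big)\le Cm^{1/2-1/v}J^2 .
\]
Repeat the construction on the remaining indices. At most $J$ rounds are needed, and $\gamma$ is subadditive under unions. \qed

\subsection{Almost sure rates}\label{app_as}

Let $2<q<p<r$ and $H_0(x)=\min\{x^q,x^r\}$. With $t=x2^{-j/p}$, we have $2^jH_0(t)=x^p\min\{t^{q-p},t^{r-p}\}$. This decays geometrically in $|j-p\log_2x|$, so
\begin{equation}\label{eq_sum}
\sum_{j\ge0}(1+j)^{d-1}2^jH_0(x2^{-j/p})\le Cx^p(1+\log^+x)^{d-1}.
\end{equation}
We prove the second part first.

\subsubsection*{Part 2} For $j\in\mathbb Z$, the block $\{i:2^{j-1}<b_i\le2^j\}$ is a finite interval, and it is empty for all sufficiently negative $j$. Apply Proposition \ref{prop_main} to each block independently, with the admissible function $H(\cdot/2^j)$. The block errors $\Delta^{(j)}$ satisfy
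\[
\sum_j\E H\big(\Delta^{(j)}/(K2^j)\big)\le C\sum_i\E H(|\eta_i|/b_i)<\infty .
\]
Hence $\Delta^{(j)}=o(2^j)$ almost surely. If $n$ lies in block $J$, then $\Delta_n\le\sum_{j\le J}\Delta^{(j)}=o(b_n)$. For the last assertion, take $r<1/a$, $H=H_0$ and $b_i=i^{1/p}$, and use \eqref{eq_sum} with $d=1$.

\subsubsection*{Part 1} It suffices to couple the array with i.i.d.\ standard Gaussians $Y_k$, since these can be realised as the increments of a Brownian sheet over unit cubes.

For sufficiency in (a), partition $\mathbb N^d$ into the boxes $\Lambda_j=\prod_{i\le d}[2^{j_i},2^{j_i+1})$, $j\in\mathbb Z_{\ge0}^d$. The box $\Lambda_j$ has $2^{s(j)}$ sites, where $s(j)=j_1+\cdots+j_d$. On each box independently, apply Propositions \ref{prop_main} and \ref{prop_classes} with the function $H_0(\cdot/2^{s(j)/p})$. Let $\Delta^{(j)}$ be the maximal error over the rectangles in $\Lambda_j$. At most $(1+s)^{d-1}$ boxes have $s(j)=s$, so \eqref{eq_sum} yields
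\[
\sum_j\E H_0\big(\Delta^{(j)}/(K2^{s(j)/p})\big)\le C\,\E|X|^p(1+\log^+|X|)^{d-1}<\infty .
\]
Almost surely, for every $\delta>0$, we then have $\Delta^{(j)}\le\delta2^{s(j)/p}$ for all but finitely many $j$. For $n\in\Lambda_J$, it follows that
\[
|S_n-W(n)|\le\sum_{j\le J}\Delta^{(j)}\le O(1)+C_{p,d}\,\delta\,|n|^{1/p}.
\]

For sufficiency in (b), enumerate $\mathbb N^d$ so that each cube $\{1,\ldots,N\}^d$ is an initial segment. Apply part 2 to the class of rectangles, with $Z_i$ the $i$-th site.

For necessity, note that $X_k-Y_k$ is an alternating sum of the values of $S-W$ at the corners of the unit cube below $k$. Also, $Y_k=o(|k|^{1/p})$ almost surely, by the Borel--Cantelli lemma. The rate in (a) therefore forces $X_k=o(|k|^{1/p})$ almost surely. By independence, $\sum_k\PP[|X|^p>|k|]<\infty$. The number of $k$ with $|k|<x$ is of order $x(\log x)^{d-1}$, which gives the stated moment condition. For (b), the same argument applies with $(\max_ik_i)^d$ in place of $|k|$, and the corresponding count is of order $x$. \qed

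\end{document}
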